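\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\spr}[1]{\langle #1\rangle}
\newcommand{\eop}{\hfill$\diamond$\medskip}

\begin{document}

\title{Stationary Solutions of Infinite Horizon Backward Equations and Cube Root Bounds for Longest Chains in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every $d\geq2$, the length of the longest chain among $n$ independent uniform points of $[0,1]^d$ differs from $c_dn^{1/d}$ by at most $Cn^{1/(3d)}(\log n)^2$, in $L^2$ and with high probability. For $d\geq3$ the best exponent known was $1/(2d)$. We solve an infinite horizon backward equation driven by a periodic Poisson process, and its unique solution is a pathwise stationary solution of the corresponding growth model. We show that the increments of this solution along the coordinate axes are sub-Poissonian, whatever the period. This estimate replaces the explicit invariant measure that is available only in the plane, and the cube root bound follows from it.
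\end{abstract}

\section{Introduction, Notation and Main Results}

The size of the fluctuations of an optimal path in a random medium is a central question in the theory of random growth. A classical instance is the longest chain problem. Order $\R^d$ coordinatewise, call a totally ordered set a chain, and let $\Lambda_n$ be the largest cardinality of a chain among $n$ independent uniform points of $[0,1]^d$. For $d=2$ this is Ulam's longest increasing subsequence. Bollob\'as and Winkler \cite{bo-wi} proved that $n^{-1/d}\Lambda_n$ converges in probability to a constant $c=c_d\in(0,\infty)$. Bollob\'as and Brightwell \cite{bo-br} showed that $\Lambda_n-cn^{1/d}$ is of order at most $n^{1/(2d)}$, up to logarithms, and the inequality of Talagrand \cite{ta} gives ${\rm Var}\,\Lambda_n=O(n^{1/d})$. These are square root bounds, as for a sum of $n^{1/d}$ independent terms.

In the plane the true order is the cube root. This was proved by Baik, Deift and Johansson \cite{bdj} from exact formulas, and Johansson \cite{jo} found the transversal exponent $2/3$. Cator and Groeneboom \cite{ca-gr} recovered the cube root from the stationary version of Hammersley's process, whose increments are exactly Poisson (Aldous and Diaconis \cite{al-di}). For $d\geq3$ no exact formula is known, nor is an explicit invariant measure known for the associated growth model, which was studied by Sepp\"al\"ainen \cite{se}. It has been an open problem to improve the square root bound by a power in any dimension $d\geq3$. To our knowledge the same is true of the other standard first and last passage models in these dimensions, where the method of Benjamini, Kalai and Schramm \cite{bks} saves a logarithm; see Graham \cite{gr}, Auffinger, Damron and Hanson \cite{adh} and, for a recent account, Reese and Sethuraman \cite{re-se}.

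In this paper we solve this problem for longest chains by proving the cube root bound in every dimension. We start from the idea of Zhang and Zhao \cite{zh-zh1}, \cite{zh-zh2}, developed for SPDEs, that a stationary solution can be found without knowing an invariant measure. One solves a backward equation on an infinite horizon as a limit of finite horizon problems, and uniqueness forces the solution to commute with the shifts of the noise. Their equation forgets its horizon because of a monotonicity condition. Ours does so because we make the noise periodic. The rate of forgetting deteriorates as the period grows, but since the horizon is infinite, this rate does not enter our estimate.

The new ingredient is an inequality for the increments of this solution. We add one point to the noise and move it back to the horizon, and we find a quantity that is monotone along the way. This was suggested by the integration by parts formula of Gu and Quastel \cite{gu-qu} for the one-dimensional KPZ equation. They use the meeting of two paths in the plane. We use a superadditivity property, which holds in every dimension. The other tools are known. Regeneration at ``posts'' comes from the theory of random orders \cite{abbj}, and the passage from a size bias inequality to tail bounds is standard \cite{ar-ba}. The use of curvature to confine optimal paths goes back to Newman and Piza \cite{ne-pi}, and the comparison of passage times in two parallel tubes appears in Chatterjee \cite{ch}.

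Fix $d\geq2$. Throughout, $C$ is a generic constant depending only on $d$, and ``large'' means larger than such a constant. Let $e_1,\dots,e_d$ be the standard basis and $\one=(1,\dots,1)$. For $x\in\R^d$ and $v\in[0,\infty)^d$ put
\[
\tau(x)=x_1+\dots+x_d,\qquad \spr{x}=\max_ix_i-\min_ix_i,\qquad G(v)=(v_1\cdots v_d)^{1/d}.
\]
The seminorm $\spr{x}$ measures the distance from the diagonal, and $|x|_\infty\leq\spr{x}$ when $\tau(x)=0$. Given a locally finite set $\omega\subset\R^d$ and $y\leq z$, let $L(y,z)$ be the length of the longest chain in $\{x\in\omega:y\leq x\leq z,\ x\neq y\}$.

When $\omega$ is a Poisson process of unit intensity on $\R^d$, write $H(t)=L(0,t\one)$. Positive diagonal maps of determinant one preserve the order and the law of $\omega$, so
\begin{equation}\label{scale}
L(y,z)\ \mbox{has the same law as}\ H\big(G(z-y)\big).
\end{equation}
Computing the expected number of chains with $k$ points gives
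\begin{equation}\label{first}
\PP(H(t)\geq k)\leq t^{dk}(k!)^{-d}\leq({\rm e}t/k)^{dk}.
\end{equation}
By the theorem of Bollob\'as and Winkler and the uniform integrability supplied by (\ref{first}),
\begin{equation}\label{lln}
H(t)/t\longrightarrow c\quad\mbox{in } L^1\mbox{ as } t\to\infty.
\end{equation}

For a positive integer $N$ let $\Gamma=\{\gamma\in N\Z^d:\tau(\gamma)=0\}$. The {\em $N$-periodic Poisson process} is the Poisson process of unit intensity on the cylinder $\R^d/\Gamma$, regarded as a $\Gamma$-periodic subset $\omega$ of $\R^d$. Its law is invariant under permutations of the coordinates and under all the shifts $\theta_x\omega=\omega-x$. In any cube of side less than $N$ it is an ordinary Poisson process. We consider the following infinite horizon backward equation:
\begin{equation}\label{back}
Y(z)=\max\big\{Y(y)+L(y,z):\ y\leq z,\ \tau(y)=s\big\},\qquad z\in\R^d,\quad-\infty<s<\tau(z).
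\end{equation}
This is the dynamic programming equation of the growth model. No data are prescribed at any level $s$.

\begin{defi}
A solution of Eq.(\ref{back}) is a $\Gamma$-periodic function $Y:\R^d\to\Z$ with $Y(0)=0$ which satisfies (\ref{back}) for all $z$ and $s$.
\end{defi}

Since $L\geq0$, every solution is nondecreasing. We will prove the following two theorems about this equation.

\begin{thm}\label{stat}
Let $\omega$ be the $N$-periodic Poisson process. There is a set of full measure, invariant under all shifts, on which Eq.(\ref{back}) has a unique solution. This solution is perfectly stationary, that is, on this set
\begin{equation}\label{cov}
Y(x+z,\omega)-Y(x,\omega)=Y(z,\theta_x\omega)\quad\mbox{for all } x,z\in\R^d.
\end{equation}
Moreover $\E Y(z)=\rho_N\tau(z)$ for a constant $\rho_N\geq0$.
\end{thm}

\begin{thm}\label{sub}
Let $x\in\R^d$, $1\leq i\leq d$ and $0<r<N$. The increment $X=Y(x+re_i)-Y(x)$ satisfies
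\begin{equation}\label{mgf}
\E\,{\rm e}^{\lambda X}\leq\exp\big(\rho_Nr({\rm e}^\lambda-1)\big)\quad\mbox{for all }\lambda\in\R.
\end{equation}
In particular ${\rm Var}\,X\leq\E X=\rho_Nr$. Furthermore $\rho_N\to c/d$ as $N\to\infty$.
\end{thm}

The main result concerns the ordinary Poisson process.

\begin{thm}\label{main}
For all large $T$, with probability at least $1-\exp(-(\log T)^2/C)$,
\[
|H(T)-cT|\leq CT^{1/3}(\log T)^2
\]
and every point $x$ of every longest chain in $[0,T]^d$ satisfies $\spr{x}\leq CT^{2/3}\log T$.
\end{thm}

\begin{cor}\label{points}
For every $d\geq2$ and $n\geq2$,
\[
\E\big(\Lambda_n-c_dn^{1/d}\big)^2\leq Cn^{2/(3d)}(\log n)^4.
\]
With probability tending to one faster than any power of $n$, all longest chains stay within distance $Cn^{-1/(3d)}\log n$ of the diagonal of $[0,1]^d$.
\end{cor}

\begin{rmk}
In the usual notation for the scaling exponents, these results say that $\chi\leq1/3$ and $\xi\leq2/3$ in every dimension. Corollary \ref{points} bounds both the variance and the error in the mean. The exponents are sharp for $d=2$. For $d\geq3$ we do not determine their true values, which are expected to be smaller still.
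\end{rmk}

In Section \ref{s2} we prove the basic inequality on a finite horizon. In Section \ref{s3} we send the horizon to infinity and then deduce the bounds for longest chains.

\section{Finite Horizon Problems and the Effect of an Extra Point}\label{s2}

\subsection{Setting and main result}

On the cylinder $\R^d/\Gamma$ write $x\preceq z$ if $x\leq z+\gamma$ for some $\gamma\in\Gamma$. The function $\tau$ is well defined on the cylinder and is strictly increasing for $\preceq$, so $\preceq$ is a partial order. Every chain in $\R^d$ projects injectively to a $\preceq$-chain. Conversely, a finite $\preceq$-chain below $z$ can be lifted, from its top point downwards, to a chain in $\R^d$ below $z$. For a subset $\zeta$ of the cylinder let
\[
h_\zeta(z)=\mbox{the length of the longest $\preceq$-chain in }\{x\in\zeta:x\preceq z\}.
\]
We write $\zeta+x$ for $\zeta\cup\{x\}$. Note that $h_\zeta\leq h_{\zeta+x}\leq h_\zeta+1$.

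The vectors $N(e_i-e_d)$, $i<d$, form a basis of $\Gamma$. Hence each point of the cylinder has a unique representative $(s,a)$ with $s\in[0,N)$ and $a\in M=[0,N)^{d-2}\times\R$. We call $s$ its {\em time} and $a$ its {\em mark}, and we let $\sigma(a)$ be the sum of the coordinates of $a$. We also allow $s=N$. We will use two facts.
\begin{description}
\item[(O.1).] Let $|s-s'|<N$. Whether $(s,a)\preceq(s',a')$ holds depends only on $a$, $a'$ and on whether $s\leq s'$. If it holds when $s>s'$, then it holds when $s\leq s'$. In either case it implies $\sigma(a)\leq\sigma(a')$.
\item[(O.2).] The points $(N,a)$ and $(0,a^+)$ coincide, where $a^+$ is obtained by adding $N$ to the last coordinate of $a$.
\end{description}
To see (O.1), note that for $\gamma_1\in N\Z$ the inequality $s\leq s'+\gamma_1$ means $\gamma_1\geq0$ if $s\leq s'$, and $\gamma_1\geq N$ if $s>s'$. The inequalities for the other coordinates do not involve the times, and their sum is $\sigma(a)\leq\sigma(a')-\gamma_1$.

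Fix a horizon $S>N$ and put
\[
M_S=\{a\in M:-S\leq\sigma(a)\leq N\},\qquad M_S^0=\{a\in M:-S\leq\sigma(a)<-S+N\}.
\]
Both sets have finite Lebesgue measure, and $|M^0_S|=N^{d-1}$. Let $\eta$ be the finite set of points of the $N$-periodic Poisson process which lie in $[0,N)\times M_S$. For $0<t<r<N$ define
\[
X_S=h_\eta(re_1)-h_\eta(0),\qquad W_t=\int_{M_S^0}\big(h_{\eta+(0,a)}(te_1)-h_\eta(te_1)\big)\,da .
\]
Thus $W_t\in[0,N^{d-1}]$ measures the effect of an extra point placed at the horizon. The aim of this section is to prove

\begin{thm}\label{finite}
We have $\E X_S=\int_0^r\E W_t\,dt$, and for every nondecreasing $f:\Z\to[0,1]$,
\begin{equation}\label{sb0}
\E[X_Sf(X_S)]\leq\int_0^r\E[W_tf(X_S+1)]\,dt.
\end{equation}
\end{thm}

\subsection{Moving the extra point}

Fix $t$, $r$ and $f$, and call $0$, $te_1$ and $re_1$ the {\em targets}. For integer valued functions $g\leq h$ on the targets define
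\[
Q(g,h)=f\big(h(re_1)-g(0)\big)\,\big(h(te_1)-g(te_1)\big).
\]
Clearly $Q(h,h)=0$. If $g\leq h\leq k$, then $f(h(re_1)-g(0))$ and $f(k(re_1)-h(0))$ are both at most $f(k(re_1)-g(0))$. Therefore
\begin{equation}\label{super}
Q(g,h)+Q(h,k)\leq Q(g,k),
\end{equation}
with equality when $f\equiv1$.

Let $I\subset(0,N)$ be an open interval containing neither $t$ nor $r$, and let $\zeta$ be a finite set of points with times in $(0,N)\setminus I$. Denote by $h_a$ the function $h_{\zeta+(s,a)}$ on the targets, where $s\in I$. Denote by $h_{ab}$ the function $h_{\zeta+(s,a)+(s',b)}$ on the targets, where $s<s'$ both lie in $I$. By (O.1) these functions do not depend on the choice of the times. We state the key property now and prove it in the next subsection.

\begin{prop}\label{swap}
If $\sigma(a)\neq\sigma(b)$, then
\[
D(a,b):=Q(h_b,h_{ba})-Q(h_b,h_{ab})+Q(h_a,h_{ab})-Q(h_a,h_{ba})\leq0,
\]
with equality when $f\equiv1$.
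\end{prop}

{\em Proof of Theorem \ref{finite}}. For $s\in[0,N]$ and $a\in M$ put
\[
q(s,a)=\E\,Q\big(h_\eta,h_{\eta+(s,a)}\big)\in[0,1],\qquad\Psi(s)=\int_{M_S}q(s,a)\,da .
\]
The position of the extra point relative to the target $0$ plays no role here, because $Q(g,h)$ does not involve $h(0)$.

\underline{Monotonicity}. Let $[s,s']\subset[0,N]$ contain neither $t$ nor $r$, and put $I=(s,s')$ and $\varepsilon=s'-s$. Let $\zeta$ be the set of points of $\eta$ with times outside $I$. The number of the remaining points is Poisson with mean $\varepsilon|M_S|$, their marks are uniform on $M_S$, and they are independent of $\zeta$.

If there is no such point, then by (O.1) moving the extra point from time $s$ to time $s'$ does not change $Q$. If there is exactly one, with mark $b$, the move changes $Q(h_b,h_{ab})$ into $Q(h_b,h_{ba})$. Two or more points occur with probability $O(\varepsilon^2)$. Symmetrizing in $a$ and $b$, we obtain
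\[
\Psi(s')-\Psi(s)=\frac{\varepsilon}{2}\,{\rm e}^{-\varepsilon|M_S|}\int_{M_S}\int_{M_S}\E D(a,b)\,da\,db+O(\varepsilon^2),
\]
where the implied constant depends only on $|M_S|$. By Proposition \ref{swap} the first term is nonpositive. Subdividing intervals, we conclude that $\Psi$ is nonincreasing on each of $[0,t)$, $(t,r)$ and $(r,N]$. It is constant on each of them when $f\equiv1$.

\underline{The jumps}. Almost surely no point of $\eta$ has time $t$ or $r$. When $s$ increases through $r$, the value $h_{\eta+(s,a)}(re_1)$ can only decrease, by (O.1), and nothing else in $Q$ changes. So $\Psi(r+)\leq\Psi(r-)$, with equality when $f\equiv1$.

When $s$ increases through $t$, only $h_{\eta+(s,a)}(te_1)$ changes. It decreases by
\[
j(t,a)=h_{\eta+(t,a)}(te_1)-\lim_{u\uparrow t}h_{\eta+(t,a)}(ue_1)\geq0.
\]
Hence
\[
J(t):=\Psi(t-)-\Psi(t+)=\int_{M_S}\E\Big[f\big(h_{\eta+(t,a)}(re_1)-h_\eta(0)\big)\,j(t,a)\Big]da .
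\]

\underline{The end points}. By (O.2), $q(N,a)=q(0,a^+)$. The map $a\mapsto a^+$ preserves Lebesgue measure and increases $\sigma$ by $N$. Also $q(0,a)=0$ when $\sigma(a)>N$, since then $(0,a)\not\preceq te_1$. Thus $\Psi(0)-\Psi(N)=\int_{M_S^0}q(0,a)\,da$. Using the previous two steps and $h_{\eta+(0,a)}\leq h_\eta+1$, we get
\begin{equation}\label{flux}
J(t)\leq\Psi(0)-\Psi(N)\leq\E[W_tf(X_S+1)],
\end{equation}
with equalities when $f\equiv1$.

Finally, $u\mapsto h_\eta(ue_1)$ is a step function on $[0,r]$ which jumps only at the times of points of $\eta$, and $X_S$ is the sum of its jumps. The Mecke formula (\cite{la-pe}, Theorem 4.1) states that $\E\sum_{x\in\eta}\phi(x,\eta)=\int\E\phi(x,\eta+x)\,dx$ for measurable $\phi\geq0$. It gives
\[
\E[X_Sf(X_S)]=\int_0^r\!\int_{M_S}\E\Big[f\big(h_{\eta+(t,a)}(re_1)-h_{\eta+(t,a)}(0)\big)\,j(t,a)\Big]da\,dt\leq\int_0^rJ(t)\,dt,
\]
again with equality when $f\equiv1$. Together with (\ref{flux}) this proves both assertions. \eop

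\subsection{Exchange of two consecutive points}

{\em Proof of Proposition \ref{swap}}. Since $D$ is symmetric, we may assume $\sigma(a)<\sigma(b)$. We refer to the two added points by their marks, and to the two time orders as $ab$ and $ba$. By (O.1), the relations of $a$ and $b$ with the points of $\zeta$ and with the targets are the same in both orders, and $b\preceq a$ holds in neither. If the relation between $a$ and $b$ is also the same in both orders, then $h_{ab}=h_{ba}$ and $D(a,b)=0$.

Otherwise $a\preceq b$ in the order $ab$, while $a$ and $b$ are incomparable in the order $ba$. Then
\[
h_{ba}=\max(h_a,h_b)\leq h_{ab}.
\]
By transitivity in the order $ab$, every point of $\zeta$ below $a$ is below $b$, and every target or point of $\zeta$ above $b$ is above $a$. By transitivity in the order $ba$, no point of $\zeta$ is both above $a$ and below $b$. Let $\alpha$ and $\beta$ be the lengths of the longest chains of $\zeta$ below $a$ and below $b$ respectively. Then $\alpha\leq\beta$. These two numbers do not depend on the target, so the following alternative applies to all three targets at once.

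Suppose $\beta\geq\alpha+1$. In a chain containing both $a$ and $b$, at most $\alpha+1$ points lie strictly below $b$. We may replace them by a chain of $\beta$ points of $\zeta$. So $h_{ab}=h_{ba}$, and $D(a,b)=0$.

Suppose $\beta=\alpha$. In a chain of $\zeta+b$ containing $b$, we may replace $b$ and the points below it by $a$ and a chain of $\alpha$ points below $a$. So $h_b\leq h_a=h_{ba}\leq h_{ab}$, and
\[
D(a,b)=Q(h_b,h_a)+Q(h_a,h_{ab})-Q(h_b,h_{ab}).
\]
The assertion now follows from (\ref{super}). \eop

\section{Stationary Solutions and Fluctuations of Longest Chains}\label{s3}

We first pass to the infinite horizon. We then use the stationary solution to study chains which start from a hyperplane, and at the end we return to the cube.

\subsection{Proofs of Theorem \ref{stat} and Theorem \ref{sub}}

If $\tau(z)-\tau(x)\geq dN$, then $x\preceq z$. Indeed, we can choose $\gamma\in\Gamma$ so that the first $d-1$ coordinates of $z+\gamma-x$ lie in $[0,N)$, and then the last one is positive.

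We say that there is a {\em post at level} $j\in\R$ if the slab $\{|\tau-j|\leq2dN\}$ of the cylinder contains exactly one point $p$ of the configuration, and $|\tau(p)-j|\leq dN$. Such a point is comparable with every point outside the slab. Suppose that $\zeta$ has a post at level $j$, and let $\zeta^-$ and $\zeta^+$ be the parts of $\zeta$ below and above the slab. If $\zeta^-$ is finite, then
\begin{equation}\label{split}
h_\zeta(z)=(\mbox{length of the longest $\preceq$-chain in }\zeta^-)+1+h_{\zeta^+}(z)\quad\mbox{for }\tau(z)>j+2dN.
\end{equation}
For the periodic Poisson process, the events that there is a post at level $j$, for $j\in5dN\Z$, are independent and have the same positive probability.
\medskip

{\em Proof of Theorem \ref{stat}}. The set of locally finite $\Gamma$-periodic configurations with posts at arbitrarily low levels is shift invariant and has full measure. Let $\omega$ belong to it.

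\underline{Existence}. Let $Y^T(z)$ be the length of the longest chain in $\{x\in\omega:x\leq z,\ \tau(x)>-T\}$. This function is $\Gamma$-periodic, and it satisfies (\ref{back}) for $s\geq-T$. Here ``$\geq$'' follows by concatenating chains. For ``$\leq$'', join the points of a longest chain by an increasing polygonal path which starts below the level $s$ and ends at $z$, and take for $y$ the point where it crosses $\{\tau=s\}$.

By (\ref{split}), on any half-space $\{\tau\geq s\}$ the function $Y^T-Y^T(0)$ does not depend on $T$ once $T$ is sufficiently large. Its limit as $T\to\infty$ is therefore a solution.

\underline{Uniqueness}. Let $Y$ be any solution. Take a post at level $j$, and let $s<j-2dN$ and $\tau(z)>j+2dN$. By periodicity and lifting, (\ref{back}) expresses $Y(z)$ as a maximum over the points $y$ of the cylinder at level $s$. The quantity maximized is $Y(y)$ plus the length of the longest $\preceq$-chain strictly above $y$ and below $z$. This chain splits at the post as in (\ref{split}). Hence $Y-h_{\omega^+}$ is constant on $\{\tau>j+2dN\}$. As $j$ can be arbitrarily low and $Y(0)=0$, this determines $Y$.

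\underline{Stationarity}. The function $z\mapsto Y(x+z,\omega)-Y(x,\omega)$ solves Eq.(\ref{back}) for the configuration $\theta_x\omega$. So (\ref{cov}) follows from uniqueness. Next, $|Y(z)|$ is at most the number of points of the cylinder configuration which are below exactly one of $0$ and $z$. These points lie in a bounded slab, so $Y(z)$ has all exponential moments. By (\ref{cov}) the function $\E Y$ is additive. It is also nondecreasing, hence linear. It vanishes on $\Gamma$, so it is a nonnegative multiple of $\tau$. \eop

{\em Proof of Theorem \ref{sub}}. By (\ref{cov}) and permutation symmetry we may take $X=Y(re_1)$. Consider posts at levels in $5dN\Z$. Let $\mathcal A^+$ be the event that one of them has its slab inside $\{-S/2<\tau<0\}$. Let $\mathcal A^-$ be the event that one of them has its slab inside $\{-S+N<\tau<-S/2\}$. Both probabilities tend to $1$ as $S\to\infty$.

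The set $\eta$ contains all points of $\omega$ with $-S+N<\tau\leq r$. So by (\ref{split}) we have $X_S=X$ on $\mathcal A^+$, and $X_S1_{\mathcal A^+}$ is a function of $\omega\cap\{\tau>-S/2\}$. The extra points in the definition of $W_t$ have $\tau<-S+N$. So (\ref{split}) also shows that $W_t1_{\mathcal A^-}$ is a function of $\omega\cap\{\tau<-S/2\}$. These two random variables are independent. Since $0\leq W_t\leq N^{d-1}$ and $0\leq f\leq1$, it follows that
\[
\sup_{0<t<r}\big|{\rm Cov}\big(W_t,f(X_S+1)\big)\big|\longrightarrow0\quad\mbox{as }S\to\infty.
\]
Theorem \ref{finite} now gives $\E[X_Sf(X_S)]\leq\E X_S\,\E f(X_S+1)+o(1)$. All the $X_S$ are bounded by the number of points in the slab $\{-dN\leq\tau\leq N\}$ of the cylinder. By dominated convergence,
\begin{equation}\label{sb}
\E[Xf(X)]\leq\rho_Nr\,\E f(X+1).
\end{equation}

Constants give equality in (\ref{sb}), and $X\geq0$. So (\ref{sb}) holds for every bounded nondecreasing $f$ on $\{0,1,2,\dots\}$. We may take $f(k)=-{\rm e}^{\lambda k}$ for $\lambda<0$ and, by monotone convergence, $f(k)={\rm e}^{\lambda k}$ for $\lambda>0$. Thus the derivative of $\log\E\,{\rm e}^{\lambda X}$ is at most $\rho_Nr{\rm e}^\lambda$ for $\lambda>0$, and at least $\rho_Nr{\rm e}^\lambda$ for $\lambda<0$. Integration from $0$ gives (\ref{mgf}). Expanding at $\lambda=0$ gives the variance bound. By changing one coordinate at a time we also get
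\begin{equation}\label{var}
{\rm Var}\,Y(z)\leq d^2\rho_N|z|_\infty\quad\mbox{for }|z|_\infty<N.
\end{equation}

It remains to find the limit of $\rho_N$. By (\ref{back}), $Y(t\one)\geq L(0,t\one)$, so $d\rho_Nt\geq\E H(t)$ for $N>t$. With (\ref{lln}) this gives $\liminf_Nd\rho_N\geq c$.

For the upper bound fix an integer $k\geq2$ and let $N>3dt$. Given $y\leq t\one$ with $\tau(y)=0$, round it down to $y^-\in(t/k)\Z^d$ and put $y^+=y^-+(t/k)\one$. There are at most $m_k=(dk+1)^d$ possible values of $y^-$, and
\[
\tau(y^+)\leq dt/k,\qquad|y^+|_\infty\leq dt,\qquad G(t\one-y^-)\leq(1+1/k)t.
\]
By (\ref{back}), $Y(t\one)\leq\max Y(y^+)+\max L(y^-,t\one)$. Take expectations, use (\ref{scale}) and (\ref{var}), and divide by $t$. This gives
\[
\Big(1-\frac1k\Big)d\rho_N\leq\Big(1+\frac1k\Big)c+m_k\Big(d\sqrt{d\rho_N/t}+\frac1t\sup_{s\leq2t}\E|H(s)-cs|\Big).
\]
In particular $\rho_N$ stays bounded. Letting $N\to\infty$, then $t\to\infty$ and then $k\to\infty$, we get $\limsup_Nd\rho_N\leq c$. \eop

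\subsection{Longest chains starting from a hyperplane}

Let $F(z)$ be the length of the longest chain in $\{x\in\omega:x\leq z,\ \tau(x)>0\}$, and put
\[
F_t=F(t\one),\qquad\Sigma_t=\{x\leq t\one:\tau(x)\geq0\}\subset[-(d-1)t,t]^d.
\]
For the ordinary Poisson process, $F(z)$ has the same law as $F_{\tau(z)/d}$, and $H(t)\leq F_t$. We say that $\mathcal P(R,A,\delta)$ holds if, for the ordinary Poisson process,
\[
\PP(|F_t-ct|>A)\leq\delta\quad\mbox{for all }0\leq t\leq R.
\]
Such a bound confines longest chains to a tube of width of order $\sqrt{RA}$. Across this tube the stationary solution fluctuates only by about the square root of the width, and this will improve the bound.

\begin{lem}\label{tube}
Let $T$ be large, $1\leq R\leq2T$ and $A\geq T^{1/3}$, and assume $\mathcal P(R,A,\delta)$. Put $\ell=(96d^2TA/c)^{1/2}$ and let $0\leq t\leq R-1$. Then, outside an event of probability at most $T^C\delta$, we have $F_t\geq ct-A$ and, for all $x\in\Sigma_t$,
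\begin{equation}\label{curv}
F(x)\leq\frac{c\tau(x)}d+2A,\qquad L(x,t\one)\leq ct-\frac{c\tau(x)}d+2A-6A\frac{\spr{x}^2}{\ell^2}.
\end{equation}
When these bounds hold, every point $x$ of every longest chain for $F_t$ satisfies $\spr{x}\leq\ell$.
\end{lem}

{\em Proof}. Let $v\geq0$ and $v\neq0$. Replacing the largest and the smallest coordinate of $v$ by their geometric mean does not change $G(v)$. So the inequality of arithmetic and geometric means gives
\begin{equation}\label{amgm}
G(v)\leq\frac{\tau(v)}d-\frac1d\Big(\sqrt{\max_iv_i}-\sqrt{\min_iv_i}\Big)^2\leq\frac{\tau(v)}d-\frac{\spr{v}^2}{4d\tau(v)}.
\end{equation}
For $x\in\Sigma_t$ let $\lfloor x\rfloor$ and $\lceil x\rceil$ be its coordinatewise roundings, and put $v=t\one-\lfloor x\rfloor$. Both $\tau(\lceil x\rceil)/d$ and $\tau(v)/d$ are at most $t+1\leq R$. The roundings take at most $T^C$ values. By (\ref{scale}), the inequality $H(s)\leq F_s$ and a union bound, outside an event of probability $T^C\delta$ we have $F_t\geq ct-A$ and
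\[
F(x)\leq F(\lceil x\rceil)\leq\frac{c\tau(x)}d+c+A,\qquad L(x,t\one)\leq L(\lfloor x\rfloor,t\one)\leq cG(v)+A
\]
for all $x\in\Sigma_t$. Now $\tau(v)/d\leq t-\tau(x)/d+1\leq2T$ and $\spr{v}^2\geq\spr{x}^2/2-1$. Hence (\ref{amgm}) gives
\[
cG(v)\leq ct-\frac{c\tau(x)}d+2c-\frac{c\spr{x}^2}{16d^2T}.
\]
Since $2c\leq A$, this proves (\ref{curv}). If $x$ lies on a longest chain for $F_t$, then
\[
ct-A\leq F_t\leq F(x)+L(x,t\one)\leq ct+4A-6A\spr{x}^2/\ell^2,
\]
so $\spr{x}\leq\ell$. \eop

\begin{prop}\label{improve}
There is a constant $C_0=C_0(d)$ such that the following holds for large $T$. Suppose
\[
1\leq R\leq2T,\qquad T^{1/3}(\log T)^2\leq A\leq T^{3/2},\qquad{\rm e}^{-(\log T)^2}\leq\delta\leq{\rm e}^{-(\log T)^2/2}.
\]
Then $\mathcal P(R,A,\delta)$ implies $\mathcal P\big(R-1,\,(TA)^{1/4}(\log T)^{3/2},\,T^{C_0}\delta\big)$.
\end{prop}

{\em Proof}. By Theorem \ref{sub} we can choose $N>3T^2$ with $|d\rho_N-c|\leq1/T$. We work with the $N$-periodic Poisson process and its stationary solution $Y$. In the cube $U=[-T^2,T^2]^d$ this is an ordinary Poisson process. So $F_t$ has its usual law, and Lemma \ref{tube} applies. Fix $0\leq t\leq R-1$ and let $\ell$ be as in that lemma. Note that $T^{2/3}\leq\ell\leq CT^{5/4}$.

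\underline{Regularity of $Y$}. By (\ref{mgf}) and the Chernoff bound, an increment $X$ of $Y$ along an axis, over a length less than $N$ and with mean $\mu$, satisfies
\[
\PP(|X-\mu|\geq u)\leq2\exp\Big(-\frac{u^2}{2(\mu+u)}\Big).
\]
For $u=4(\sqrt\mu+\log T)\log T$ this is at most $2{\rm e}^{-(\log T)^2}$. Apply this to all pairs of integer points of $[-T^2-1,T^2+1]^d$ which differ in one coordinate. Pass to general pairs of integer points by changing one coordinate at a time, and to real points by the monotonicity of $Y$. We find a constant $K=K(d)$ such that, outside an event of probability $T^C\delta$,
\begin{equation}\label{reg}
|Y(x)-Y(y)-\rho_N\tau(x-y)|\leq K\big(|x-y|_\infty^{1/2}+\log T\big)\log T\quad\mbox{for all }x,y\in U.
\end{equation}
Let $\mathcal G$ be the event on which (\ref{reg}) and the conclusions of Lemma \ref{tube} hold. Then $\PP(\mathcal G^c)\leq\delta_1:=T^C\delta$, and $\delta_1\leq T^{-2}$. Put
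\[
\Delta=2K\ell^{1/2}\log T\leq C(TA)^{1/4}\log T.
\]
The lower bound on $A$ gives $(TA)^{1/4}\leq A(\log T)^{-3/2}$. Hence $\Delta\leq A$ for large $T$.

\underline{Comparison of $Y$ with $F$}. We claim that
\begin{equation}\label{comp}
|Y(t\one)-F_t|\leq\Delta\quad\mbox{on }\mathcal G.
\end{equation}
By (\ref{back}), $Y(t\one)$ is the maximum of $Y(y)+L(y,t\one)$ over $y\in\Sigma_t$ with $\tau(y)=0$. If $\spr{y}\leq\ell$, then $|Y(y)|\leq\Delta$ by (\ref{reg}), and $L(y,t\one)\leq F_t$. If $\spr{y}>\ell$, then (\ref{reg}) gives $Y(y)\leq\Delta(\spr{y}/\ell)^{1/2}\leq A\spr{y}^2/\ell^2$. In that case (\ref{curv}) yields
\[
Y(y)+L(y,t\one)\leq ct+2A-5A\leq F_t.
\]
Hence $Y(t\one)\leq F_t+\Delta$.

Conversely, let $x$ be the lowest point of a longest chain for $F_t$ and put $y=x-(\tau(x)/d)\one$. If $F_t=0$, put $y=0$. Then $\tau(y)=0$, $\spr{y}\leq\ell$ and $L(y,t\one)=F_t$. So $Y(t\one)\geq F_t-\Delta$, which proves (\ref{comp}).

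\underline{Two disjoint tubes}. Define $Z$ in the same way as $F_t$, but using only the points with $\spr{x}\leq\ell$. Then $Z=F_t$ on $\mathcal G$. Let $w=2\ell(e_1-e_2)$ and $Z'=Z\circ\theta_w$. Since $\spr{w}=4\ell$, the variables $Z$ and $Z'$ depend on disjoint subsets of $U$. They are therefore independent.

On $\mathcal G\cap\theta_w^{-1}\mathcal G$, (\ref{comp}) and the stationarity (\ref{cov}) give
\[
|Y(t\one)-Z|\leq\Delta,\qquad|Y(t\one+w)-Y(w)-Z'|\leq\Delta.
\]
As $\tau(w)=0$ and $|w|_\infty=2\ell$, (\ref{reg}) gives $|Y(w)|\leq2\Delta$ and $|Y(t\one+w)-Y(t\one)|\leq2\Delta$. Thus $\PP(|Z-Z'|>6\Delta)\leq2\delta_1$. By independence there is a number $m$ with
\[
\PP(|Z-m|>6\Delta)\leq2\delta_1.
\]

\underline{Identification of $m$}. The event $\mathcal G'=\mathcal G\cap\{|Z-m|\leq6\Delta\}$ has probability at least $1-3\delta_1\geq1/2$, and $|Y(t\one)-m|\leq7\Delta$ on it. By the Cauchy--Schwarz inequality on the complement of $\mathcal G'$, and by (\ref{var}),
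\[
\big|\E[Y(t\one)\mid\mathcal G']-d\rho_Nt\big|\leq2\big(3\delta_1{\rm Var}\,Y(t\one)\big)^{1/2}\leq1.
\]
Since $|d\rho_Nt-ct|\leq2$, we obtain $|m-ct|\leq7\Delta+3$. So on $\mathcal G'$, for large $T$,
\[
|F_t-ct|\leq13\Delta+3\leq(TA)^{1/4}(\log T)^{3/2}.
\]
This proves the proposition. \eop

\begin{prop}\label{flat}
For large $T$, $\mathcal P\big(T,\,2T^{1/3}(\log T)^2,\,{\rm e}^{-(\log T)^2/2}\big)$ holds.
\end{prop}

{\em Proof}. For $0\leq j\leq k:=\lceil\log\log T\rceil$ put
\[
R_j=2T-j,\qquad A_j=T^{1/3+4^{-j}}(\log T)^2,\qquad\delta_j=T^{C_0j}{\rm e}^{-(\log T)^2}.
\]
For large $T$ all these triples satisfy the conditions of Proposition \ref{improve}, and
\[
(TA_j)^{1/4}(\log T)^{3/2}=A_{j+1}.
\]
For $t\leq2T$ the set $\Sigma_t$ lies in a cube of side $2dT$, and $ct\leq A_0$. So $\mathcal P(R_0,A_0,\delta_0)$ follows from (\ref{first}). By induction $\mathcal P(R_k,A_k,\delta_k)$ holds. Finally, $4^{-k}\log T\to0$, so $A_k\leq2T^{1/3}(\log T)^2$ for large $T$. \eop

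\subsection{Proofs of Theorem \ref{main} and Corollary \ref{points}}

From now on $\omega$ is the ordinary Poisson process, and $\varphi(t)=t^{1/3}(\log t)^2$.
\medskip

{\em Proof of Theorem \ref{main}}. Since $H(T)\leq F_T$, the upper bound on $H(T)$ follows from Proposition \ref{flat}.

For the lower bound we build a chain in stages. Let $t$ be large, and put $s=t/d$ and $b=(d-1)s$. The cube $[-b,s]^d$ has side $t$ and contains $\Sigma_s$. Choose a longest chain for $F_s$ by a fixed rule which uses only the points of $\Sigma_s$. Let $y$ be the projection of its lowest point along $\one$ onto $\{\tau=0\}$, with $y=0$ if the chain is empty. Apply Proposition \ref{flat} and Lemma \ref{tube} with $s+1$ in place of both $T$ and $R$. They show that, with probability at least $1-{\rm e}^{-(\log t)^2/3}$,
\begin{equation}\label{stage}
F_s\geq cs-C\varphi(t),\qquad|y|_\infty^2\leq Ct\varphi(t).
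\end{equation}
We have $\tau(y)=0$, and $\log(1+u)\geq u-u^2$ for $|u|\leq1/2$. So (\ref{stage}) implies
\[
G(y+b\one)\geq b\exp\big(-|y|_\infty^2/b^2\big)\geq t':=\Big(1-\frac1d\Big)t-C\varphi(t).
\]

The box between $-b\one$ and $y$ lies in $\{\tau\leq0\}$, whereas $y$ and $F_s$ depend only on the points with $\tau>0$. Conditionally on those points and on (\ref{stage}), the length $L(-b\one,y)$ therefore dominates $H(t')$ stochastically, by (\ref{scale}). A chain in this box can be joined to the chain chosen above. Writing $p(t,u)=\PP(H(t)<ct-u)$, we obtain
\[
p(t,u)\leq{\rm e}^{-(\log t)^2/3}+p\big(t',u-C\varphi(t)\big)\quad\mbox{for all }u.
\]

Start from $t_0=T$, put $t_{j+1}=t_j'$, and stop at the first $k$ with $t_k\leq T^{1/3}$. Since $t_j\leq(1-1/d)^jT$, we have $k\leq C\log T$ and $\sum_{j<k}\varphi(t_j)\leq C\varphi(T)$. Also $p(t_k,u)=0$ for $u\geq cT^{1/3}$. Hence
\[
\PP\big(H(T)<cT-C\varphi(T)\big)\leq C(\log T)\,{\rm e}^{-(\log T)^2/27}.
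\]
This proves the first assertion.

For the second, apply Proposition \ref{flat} and Lemma \ref{tube} with $T+1$ in place of both $T$ and $R$, so that $A=2\varphi(T+1)$. Outside an event of the required probability, every point $x$ of a longest chain in $[0,T]^d$ satisfies
\[
cT-C\varphi(T)\leq H(T)\leq F(x)+L(x,T\one)\leq cT+4A-6A\spr{x}^2/\ell^2.
\]
Thus $\spr{x}\leq C\ell\leq CT^{2/3}\log T$. \eop

{\em Proof of Corollary \ref{points}}. It suffices to consider large $n$. Put $T=n^{1/d}$. The cube $[0,T]^d$ contains exactly $n$ Poisson points with probability at least $1/(3\sqrt n)$. Conditionally on this event, the points divided by $T$ are independent and uniform in $[0,1]^d$. So the conclusions of Theorem \ref{main} hold for these points outside an event of probability
\[
3\sqrt n\,\exp\big(-(\log n)^2/C\big),
\]
which tends to zero faster than any power of $n$. This gives the assertion about the diagonal. On the exceptional event we use $|\Lambda_n-cn^{1/d}|\leq Cn$, and the bound on the second moment follows. \eop

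\begin{thebibliography}{99}
\footnotesize

\bibitem{al-di} D. Aldous, P. Diaconis, {\em Hammersley's interacting particle process and longest increasing subsequences}. Probab. Theory Relat. Fields, Vol.103 (1995), 199-213.

\bibitem{abbj} N. Alon, B. Bollob\'as, G. Brightwell, S. Janson, {\em Linear extensions of a random partial order}. Ann. Appl. Probab., Vol.4 (1994), 108-123.

\bibitem{ar-ba} R. Arratia, P. Baxendale, {\em Bounded size bias coupling: a Gamma function bound, and universal Dickman-function behavior}. Probab. Theory Relat. Fields, Vol.162 (2015), 411-429.

\bibitem{adh} A. Auffinger, M. Damron, J. Hanson, {\em 50 years of first-passage percolation}. University Lecture Series, Vol.68, American Mathematical Society (2017).

\bibitem{bdj} J. Baik, P. Deift, K. Johansson, {\em On the distribution of the length of the longest increasing subsequence of random permutations}. J. Amer. Math. Soc., Vol.12 (1999), 1119-1178.

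\bibitem{bks} I. Benjamini, G. Kalai, O. Schramm, {\em First passage percolation has sublinear distance variance}. Ann. Probab., Vol.31 (2003), 1970-1978.

\bibitem{bo-br} B. Bollob\'as, G. Brightwell, {\em The height of a random partial order: concentration of measure}. Ann. Appl. Probab., Vol.2 (1992), 1009-1018.

\bibitem{bo-wi} B. Bollob\'as, P. Winkler, {\em The longest chain among random points in Euclidean space}. Proc. Amer. Math. Soc., Vol.103 (1988), 347-353.

\bibitem{ca-gr} E. Cator, P. Groeneboom, {\em Second class particles and cube root asymptotics for Hammersley's process}. Ann. Probab., Vol.34 (2006), 1273-1295.

\bibitem{ch} S. Chatterjee, {\em The universal relation between scaling exponents in first-passage percolation}. Ann. of Math., Vol.177 (2013), 663-697.

\bibitem{gr} B. T. Graham, {\em Sublinear variance for directed last-passage percolation}. J. Theor. Probab., Vol.25 (2012), 687-702.

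\bibitem{gu-qu} Y. Gu, J. Quastel, {\em Integration by parts and invariant measure for KPZ}. arXiv:2409.08465 (2024).

\bibitem{jo} K. Johansson, {\em Transversal fluctuations for increasing subsequences on the plane}. Probab. Theory Relat. Fields, Vol.116 (2000), 445-456.

\bibitem{la-pe} G. Last, M. Penrose, {\em Lectures on the Poisson process}. Cambridge University Press (2017).

\bibitem{ne-pi} C. M. Newman, M. S. T. Piza, {\em Divergence of shape fluctuations in two dimensions}. Ann. Probab., Vol.23 (1995), 977-1005.

\bibitem{re-se} T. J. Reese, S. Sethuraman, {\em Crystal growth on locally finite partially ordered sets}. arXiv:2602.02856 (2026).

\bibitem{se} T. Sepp\"al\"ainen, {\em A growth model in multiple dimensions and the height of a random partial order}. In: Asymptotics: particles, processes and inverse problems. IMS Lecture Notes Monogr. Ser., Vol.55 (2007), 204-233.

\bibitem{ta} M. Talagrand, {\em Concentration of measure and isoperimetric inequalities in product spaces}. Publ. Math. IH\'ES, Vol.81 (1995), 73-205.

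\bibitem{zh-zh1} Q. Zhang, H. Z. Zhao, {\em Stationary solutions of SPDEs and infinite horizon BDSDEs}. J. Funct. Anal., Vol.252 (2007), 171-219.

\bibitem{zh-zh2} Q. Zhang, H. Z. Zhao, {\em Stationary solutions of SPDEs and infinite horizon BDSDEs with non-Lipschitz coefficients}. J. Differential Equations, Vol.248 (2010), 953-991.

\end{thebibliography}
\end{document}
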